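\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathrm{h}}

\begin{document}

\title[Pillai's equation with a fixed base]
{Pillai's equation with a fixed base, \\ and polynomial values with two nonzero digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bennett conjectured that, apart from eleven listed cases, the equation $a^x-b^y=c$ has at most one solution in positive integers $x$ and $y$.
Without any coprimality assumption, we reduce this conjecture to a finite computation for each value of $a$, and we prove it for all but $O(N^{1-\eta})$ of the values $a\le N$, where $\eta>0$ is an absolute constant.
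The method applies to the equation $f(z)=Aq^m+Bq^n$ for any integer polynomial $f$ with two distinct irreducible factors. We bound its solutions effectively, outside the obvious families.
For these equations this removes the Subspace Theorem from results of Corvaja and Zannier and of Bugeaud and Luca.
In particular, in every base, the perfect powers with three nonzero digits and last digit $1$ can be effectively determined.
\end{abstract}

\maketitle

\section{Introduction}

Let $a,b$ and $c$ be positive integers with $a,b>1$. Pillai's equation is
\begin{equation}\label{pillai}
a^x-b^y=c,
\end{equation}
to be solved in positive integers $x$ and $y$.
Bennett \cite{Be} showed that it never has three solutions, and he proposed a complete list of the cases with two.

\begin{conj}[Bennett]\label{conj}
If neither $a$ nor $b$ is a perfect power and equation \eqref{pillai} has two solutions, then $(a,b,c)$ is one of
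\begin{gather*}
(2,3,5),\ (2,3,13),\ (2,5,3),\ (3,2,1),\ (13,3,10),\ (91,2,89),\\
(6,2,4),\ (6,3,1215),\ (15,6,9),\ (280,5,275),\ (4930,30,4900).
\end{gather*}
\end{conj}

The five triples on the second line have $\gcd(a,b)>1$.
Miyazaki and Pink \cite[Problem 1]{MP3} proposed to attack the conjecture one value of $a$ at a time.
Call $(b,c)$ \emph{exceptional for $a$} if equation \eqref{pillai} has two solutions.

\begin{prob}[Miyazaki--Pink]\label{steps}
For a given $a$, show that there are finitely many exceptional pairs {\rm (Step 1)}, bound them effectively {\rm (Step 2)}, and determine them {\rm (Step 3)}.
\end{prob}

The earlier results on this problem that are known to us are as follows.
All three steps have been carried out for $a=2$ by Scott \cite{Sc}, for Fermat primes by Bennett \cite{Be}, for $a=13$ by Miyazaki and Pink \cite{MP3}, and for the primes $3\cdot2^r+1$ with $r\le3912$ by Miyazaki, Scott and Styer \cite{MSS}.
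Under the assumption $\gcd(a,b)=1$, Step 1 is settled for every $a$ in \cite[Theorem 1]{MP3}, and Le and Miyazaki \cite{LM} extended this to the equation $a^x+b^y=c^z$.
Both proofs are ineffective.
Under the same assumption, Step 2 is known when $a$ is any prime $3\cdot2^r+1$ \cite{MSS}, and when $a$ is divisible by a power of $2$ or of $3$ exceeding $\sqrt a$ \cite{MP2}.

Our first result settles Steps 1 and 2 in full.

\begin{thm}\label{thm-fixed}
There is an effectively computable absolute constant $C$ such that, for every $a>1$, all pairs $(b,c)$ which are exceptional for $a$ satisfy
\[
\max\{b,c\}<\exp\exp\bigl(C\,(\log a)^2\log\log 3a\bigr).
\]
\end{thm}

Our second result settles Step 3 for almost every $a$.

\begin{thm}\label{thm-almost}
There is an absolute constant $\eta>0$ such that only $O(N^{1-\eta})$ integers $a\le N$ have an exceptional pair.
In particular, Conjecture $\ref{conj}$ is true for a set of values of $a$ of density one.
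\end{thm}

Two solutions of \eqref{pillai} give an identity $b^Y-b^y=a^X-a^x$.
This leads to the more general equation
\begin{equation}\label{main}
f(z)=Aq^m+Bq^n
\end{equation}
in integers $z,m,n$ with $0\le m\le n$.
Here $f\in\Z[T]$ has degree $d\ge2$, and $q\ge2$ and $A,B\ne0$ are given integers.
Finiteness theorems for such equations were obtained from the Subspace Theorem by Corvaja and Zannier \cite{CZ} and by Bugeaud and Luca \cite{BL}. The latter is the source of the ineffectivity in \cite{MP3}.

We call a solution of \eqref{main} \emph{parametric} if there are $r,A',B'\in\Q$ and an integer $l$ with $0\le l<d$ such that
\begin{gather*}
f=A'(T-r)^l+B'(T-r)^d,\\
Aq^m=A'(z-r)^l,\qquad Bq^n=B'(z-r)^d.
\end{gather*}
The identities $(2^t+1)^2-1=2^{t+1}+2^{2t}$ give an infinite family of examples.

\begin{thm}\label{thm-main}
Assume that $f$ has at least two non-proportional irreducible factors in $\Q[T]$.
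Then in every solution of equation \eqref{main} which is not parametric, $|z|$ is less than an effectively computable constant depending only on $f,q,A$ and $B$.
\end{thm}

Our first corollary makes \cite[Proposition 4.1]{MP3}, a case of \cite[Theorem 4.2]{BL}, effective. It also dispenses with the hypothesis $\gcd(z,q)=1$.

\begin{cor}\label{cor-BL}
Fix integers $q\ge2$ and $k>l\ge1$.
The solutions of $z^k-z^l=q^n-q^m$ in positive integers $z,m,n$ with $z>1$ and $z^k\ne q^n$ are finite in number and can be effectively determined.
\end{cor}

\begin{cor}\label{cor-digits}
Fix integers $q\ge2$ and $A,B\ge1$.
The perfect powers of the form $1+Aq^m+Bq^n$ with $1\le m\le n$ and $A^2q^{2m}\ne4Bq^n$ are finite in number and can be effectively determined.
\end{cor}

Earlier effective results on perfect powers with three digits, such as \cite{Sz,BBM,BB}, restrict the base or the exponent.

The proofs start from a simple remark.
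The primes dividing $q$ are shared out among the irreducible factors of $f$, and unique factorization prevents the shares from being exactly proportional to the degrees.
When $n/m$ is bounded, we exploit the discrepancy by Runge's method in two variables.
For curves this is the principle behind the decomposition theorem of Sprind\v zuk and Bombieri \cite{Bo2}. For other forms of Runge's method in higher dimension, see Levin \cite{Le}.
When $n/m$ is large, we use the Thue--Siegel principle, as in Bombieri \cite{Bo1}.
The good initial approximation which that principle requires is supplied by the solution itself: it is a root of $f-Aq^m$.

We do not prove Conjecture \ref{conj}, nor that it has only finitely many counterexamples in all.
We also do not prove the effective Ridout inequalities suggested in \cite[Section 11.2]{MP3} as a route to Step 2; our argument avoids them.

Section \ref{sec-tools} lists the results that we quote, and Section \ref{sec-prep} contains two preliminary lemmas.
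Sections \ref{sec-comp} and \ref{sec-sep} treat the two ranges of $n/m$.
Theorem \ref{thm-main} and its corollaries are proved in Section \ref{sec-proof}, and Theorems \ref{thm-fixed} and \ref{thm-almost} in Section \ref{sec-pillai}.
We end with two open problems.

\section{Tools from Diophantine approximation}\label{sec-tools}

We write $\h$ for the absolute logarithmic height. For a polynomial, it means the projective height of the vector of coefficients.
For a polynomial $P$ over $\Z$, we let $\|P\|$ be the sum of the absolute values of the coefficients.
For an integer $M>1$, we let $\nu_M$ denote the exponent of the highest power of $M$ dividing a nonzero integer, or dividing the numerator of a fraction whose denominator is prime to $M$.

The first statement follows from Matveev \cite{Ma}.

\begin{prop}\label{matveev}
Let $\gamma_1,\gamma_2,\gamma_3$ be positive rational numbers, and let $u_1,u_2,u_3$ be integers of absolute value at most $H$, where $H\ge2$.
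If $\Lambda=\sum u_i\log\gamma_i$ is not zero, then
\[
\log|\Lambda|\ge-C\,\log H\,\prod_{i=1}^3\max\{1,\h(\gamma_i)\},
\]
where $C$ is an effectively computable absolute constant.
\end{prop}

The next is the case ${\rm g}=1$ of Bugeaud's estimate \cite[Theorem 2]{Bu}, in the form given in \cite[Proposition 2.2]{MP3}.

\begin{prop}\label{bugeaud}
Let $M>1$ be an integer.
Let $\gamma_1,\gamma_2$ be multiplicatively independent rational numbers congruent to $1$ modulo $M$, and also modulo $4$ if $M$ is even.
Let $H\ge\max\{\h(\gamma_1),\h(\gamma_2),\log M\}$.
Then, for every positive integer $u$,
\[
\nu_M(\gamma_1^u-\gamma_2)\le\frac{53.6\,H^2}{\log^4M}
\Bigl(\max\Bigl\{\log\frac{u+1}{H}+\log\log M+0.64,\ 4\log M\Bigr\}\Bigr)^2.
\]
\end{prop}

For the following, see \cite[Chapter 7]{ST}.

\begin{prop}\label{gpf}
Let $\phi\in\Z[T]$ have at least two distinct roots, and let $S$ be a finite set of primes.
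The integers $z$ for which $\phi(z)$ has no prime factor outside $S$ are effectively bounded in terms of $\phi$ and $S$.
\end{prop}

Put $\partial^{s,t}=\frac{1}{s!\,t!}\,\partial_1^s\partial_2^t$.
We need Roth's lemma in two variables \cite[Lemma 6.3.7]{BG}.

\begin{prop}\label{roth}
Let $P$ be a nonzero polynomial in two variables over $\overline\Q$, of partial degrees at most $D_1,D_2\ge1$.
Let $\xi_1,\xi_2\in\overline\Q$ and $0<\sigma\le1/2$.
Assume that
\[
D_2\le\sigma D_1,\qquad \h(P)+8D_1\le\sigma\min\{D_1\h(\xi_1),D_2\h(\xi_2)\}.
\]
Then $\partial^{s,t}P(\xi_1,\xi_2)\ne0$ for some $s,t$ with $s/D_1+t/D_2\le4\sqrt\sigma$.
\end{prop}

The last is the refinement of the Bombieri--Pila bound due to Castryck, Cluckers, Dittmann and Nguyen \cite[Theorem 3]{CCDN}.

\begin{prop}\label{ccdn}
An integral curve of degree $D$ in $\mathbb A^3_\Q$ has
$O\bigl(D^3H^{1/D}(\log H+D)\bigr)$
integer points with coordinates of absolute value at most $H$, for any $H\ge1$.
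The implied constant is absolute.
\end{prop}

\section{Two preliminary lemmas}\label{sec-prep}

Let $f_0$ be the leading coefficient of $f$.
Multiplying \eqref{main} by $f_0^{d-1}$ and taking $f_0z$ as the unknown does not change which solutions are parametric.
So from now on $f$ is monic.

Let $g\in\Z[T]$ be a monic factor of $f$, coprime to $f/g$, of degree $e$ with $0<e<d$.
Let $Q$ be a positive divisor of $q$, coprime to $q/Q$.
We say that $(g,Q)$ is an \emph{unbalanced pair} for the solution $(z,m,n)$ if
\begin{equation}\label{unbal}
Q^m\mid g(z)^2\qquad\text{and}\qquad\delta:=\frac{\log Q}{\log q}-\frac ed>0.
\end{equation}

\begin{lem}\label{lem-unbal}
Under the hypothesis of Theorem $\ref{thm-main}$, every solution in which $f(z)\ne0$ and $m$ exceeds an effectively computable constant has an unbalanced pair.
\end{lem}

\begin{proof}
Write $f=f_1\cdots f_k$, where $k\ge2$ and the $f_i$ are powers of distinct monic irreducible polynomials.
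For each prime $p\mid q$, choose an index $i(p)$ maximizing $\nu_p(f_i(z))$.
For $i\ne i(p)$, the number $\nu_p(f_i(z))$ is at most the valuation of the resultant of $f_i$ and $f_{i(p)}$.
Since $q^m\mid f(z)$, we get $2\nu_p(f_{i(p)}(z))\ge m\,\nu_p(q)$ for large $m$.

Put $Q_i=\prod_{i(p)=i}p^{\nu_p(q)}$.
The numbers $\log Q_i/\log q$ sum to $1$, and so do the numbers $\deg f_i/d$.
If they agreed for every $i$, then $Q_1$ and $Q_2$ would be coprime, greater than $1$ and multiplicatively dependent, which is impossible.
Hence $(f_i,Q_i)$ is unbalanced for some $i$.
\end{proof}

For given $f$ and $q$ there are finitely many possible pairs $(g,Q)$, so $\delta$ has an effectively computable positive lower bound.

The second lemma is an instance of Fried's method \cite{Fr}.

\begin{lem}\label{lem-red}
Let $E=A'U^l+B'U^k$, where $A',B'$ are nonzero integers and $k>l\ge1$ are coprime.
\begin{itemize}
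\item[\rm(i)] $E$ is not a composite of two polynomials of degree greater than $1$.
\item[\rm(ii)] If $f(T)-E(U)$ is reducible over $\Q$, then $f=E\circ\phi$ for some $\phi\in\Q[T]$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The nonzero critical points of $E$ are the roots $u$ of $lA'+kB'u^{k-l}$.
They are simple, and the values $E(u)=A'(1-l/k)u^l$ are nonzero and distinct.
Suppose that $E=E_0\circ\psi$ with both degrees greater than $1$.
Over a critical value of $E_0$, the polynomial $E$ has at least $\deg\psi\ge2$ critical points, counted with multiplicity.
So $0$ is the only critical value of $E_0$, and hence $E_0$ has a single root.
Then $E$ has no simple root, which is false.

(ii) Let $t=f(T)$, and let $\Omega$ be the splitting field of $E(U)-t$ over $\C(t)$.
Its Galois group is primitive by (i) and L\"uroth's theorem, and it contains a transposition. Therefore it is $S_k$.
The Galois group of $E(U)-t$ over $\C(T)$ is the subgroup $G$ fixing $\Omega\cap\C(T)$.
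This field is totally ramified over $t=\infty$, where $\Omega$ has ramification index $k$. So $G$ has index at most $k$.
By hypothesis $G$ is intransitive, and an intransitive subgroup of $S_k$ of index at most $k$ is the stabilizer of a point.
Thus $E(U)-f(T)$ has exactly two irreducible factors over $\C$, one of which is $U-\phi(T)$ with $\phi\in\C[T]$.
As the polynomial is reducible over $\Q$, both factors are defined over $\Q$.
\end{proof}

\section{Case where $m$ and $n$ are comparable}\label{sec-comp}

For the application to Pillai's equation we need bounds which are polynomial in all the data.
Given $\Gamma\ge2$, we call a quantity \emph{small} if its absolute value is at most $\Gamma^C$, for an effectively computable absolute constant $C$.
We call a polynomial $P$ over $\Z$ \emph{small} if $\deg P$ and $\log\|P\|$ are small.

\begin{lem}\label{lem-runge}
Let $s\in\{1,2\}$, and let $E\in\Z[U_1,\dots,U_s]$ be nonzero with $E(0)=0$.
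Suppose that
\[
f(z)=E(q^{m_1},\dots,q^{m_s}),\qquad 1\le m_1\le m_s,
\]
and that $(g,Q)$ satisfies \eqref{unbal} with $m_1$ in place of $m$.
Let $\Gamma$ be an upper bound for $d$, $1/\delta$, $m_s/m_1$, $\deg E$, $\log\|f\|$ and $\log\|E\|$.
Then either $m_1$ is small, or there is a small nonzero $P\in\Z[U_1,\dots,U_s,T]$ with $\deg_TP<d$ and $P(q^{m_1},\dots,q^{m_s},z)=0$.
\end{lem}

\begin{proof}
Give $U_i$ the weight $m_i$. Put
\begin{gather*}
\mu=\lceil(\Gamma^2+2)/\delta\rceil,\qquad w=e\mu+1,\qquad w'=d\mu,\qquad J=e\mu w',\\
W_0=Jm_s,\qquad W_1=W_0+w'm_1,\qquad K=2\lceil W_1/m_1\rceil.
\end{gather*}
Let $R$ be the quotient of $\Z[U_1,\dots,U_s]$ by the monomials of weight at least $W_1$, and let $\mathcal M=R[T]/(f-E)$.
This is a free $R$-module with basis $1,T,\dots,T^{d-1}$, and its rank over $\Z$ is small.
Let $\mathcal V\subset\mathcal M$ be the $\Z$-span of the products of these basis elements with the monomials in the $U_i$ whose weights lie in $[W_0,W_0+wm_1)$.
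We claim that $\mathcal V_\Q$ contains a nonzero element of $g^K\mathcal M_\Q$.

The ring $R_\Q$ is local Artinian with residue field $\Q$.
By Hensel's lemma, the factorization $f=g\cdot(f/g)$ lifts to a factorization $f-E=G_1G_2$ into comaximal monic polynomials over $R_\Q$.
The element $g$ is invertible modulo $G_2$.
Hence $\mathcal M_\Q/g^K\mathcal M_\Q$ is a quotient of $R_\Q[T]/(G_1)$, and is generated by $e$ elements over $R_\Q$.
It follows that the image of $\mathcal V_\Q$ in this quotient has dimension at most $e$ times the number of monomials with weight in $[W_0,W_1)$.

If $s=1$, this bound is $ew'$, while $\dim\mathcal V_\Q=dw=ew'+d$.
If $s=2$, we count monomials according to the exponent of $U_2$. The bound is then at most $ew'(J+1+w')$, while
\[
\dim\mathcal V_\Q\ge dw(J+1)=ew'(J+1)+d(J+1)>ew'(J+1+w').
\]
This proves the claim.

The relation $P=g^KP'$, with $P\in\mathcal V$ and $P'\in\mathcal M$, is a linear system over $\Z$.
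The number of unknowns is small, and so are the logarithms of the absolute values of the nonzero coefficients.
By Cramer's rule, its solution space has a basis consisting of pairs of small polynomials.
By the claim, one of these pairs has $P\ne0$.

Let $I=q^{-W_0}P(q^{m_1},\dots,q^{m_s},z)$, which is an integer.
Both $g(z)^K$ and the values of the monomials of weight at least $W_1$ are divisible by $Q^{W_1}$.
Since $\gcd(Q,q/Q)=1$, we see that $Q^{w'm_1}$ divides $I$.
On the other hand, $|z|\le\max\{2\|f\|,|2f(z)|^{1/d}\}$ and $|f(z)|\le\|E\|\,q^{\Gamma^2m_1}$. So, if $I\ne0$, then
\[
w'm_1\log Q\le\log|I|\le(w+\Gamma^2)\,m_1\log q+\Gamma^{O(1)}.
\]
As $w'\log Q/\log q-w-\Gamma^2=d\mu\delta-1-\Gamma^2\ge1$, this makes $m_1$ small.
\end{proof}

\begin{prop}\label{prop-comp}
Let $(z,m,n)$ be a solution of equation \eqref{main} with $m\ge1$ and $f(z)\ne0$, having an unbalanced pair.
Let $\Gamma$ be an upper bound for
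\[
d,\quad 1/\delta,\quad n/m,\quad\log q,\quad\log\|f\|,\quad\log(|A|+|B|).
\]
Then either $m$ is small, or there are coprime integers $k>l\ge1$, an integer $t\ge0$, and $\phi\in\Q[T]$ such that $m_0=m-lt$ and $n_0=n-kt$ are nonnegative and small, and
\begin{equation}\label{struct}
f=Aq^{m_0}\phi^l+Bq^{n_0}\phi^k,\qquad\phi(z)=q^t.
\end{equation}
\end{prop}

\begin{proof}
Assume that $m$ exceeds a sufficiently large fixed power of $\Gamma$.
Lemma \ref{lem-runge} with $E=AU_1+BU_2$ gives a polynomial $P$.
Since $f-E$ is irreducible and $\deg_TP<d$, the resultant of $P$ and $f-E$ with respect to $T$ is a small nonzero polynomial. It vanishes at $(q^m,q^n)$.
A term of largest weight in it must be cancelled by the other terms, so two of its monomials have weights differing by a small amount.
Thus $km-ln$ is small for some small integers $k,l$, not both zero.
As $m$ is large and $m\le n$, we may take $k\ge l\ge1$ and $\gcd(k,l)=1$.

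Put $t=\min\{\lfloor m/l\rfloor,\lfloor n/k\rfloor\}$.
Then $m_0,n_0\ge0$, one of them is less than $k$, and $km_0-ln_0=km-ln$.
So $m_0$ and $n_0$ are small, and $t$ is large.
With $A'=Aq^{m_0}$, $B'=Bq^{n_0}$ and $u=q^t$, we have
\[
f(z)=E_1(u),\qquad E_1=A'U^l+B'U^k.
\]
Here $E_1\ne0$, because $f(z)\ne0$.
Apply Lemma \ref{lem-runge} again, with $s=1$, $m_1=t$, and a fixed power of $\Gamma$ in place of $\Gamma$.
If $f(T)-E_1(U)$ were irreducible over $\Q$, the resultant would be a small nonzero polynomial vanishing at $q^t$, and $t$ would be small.
So it is reducible. In particular $k>l$, and $f=E_1\circ\phi$ for some $\phi\in\Q[T]$ by Lemma \ref{lem-red}.

The rational number $u'=\phi(z)$ satisfies $E_1(u')=E_1(u)$. Hence $B'u'\in\Z$, and
\[
\bigl||u'|-u\bigr|\cdot\max\{|u'|,u\}^{k-1}\le\bigl||u'|^k-u^k\bigr|\le2|A'|\max\{|u'|,u\}^{k-1}.
\]
Thus $u'=\pm u+r$, where $r\in\Q$ and $\h(r)$ is small.
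The polynomial $E_1(\pm U+r)-E_1(U)$ vanishes at $q^t$, and $t$ is large, so it is identically zero.
Replacing $\phi$ by $\pm(\phi-r)$, we obtain \eqref{struct}.
\end{proof}

\section{Case where $n$ is large relative to $m$}\label{sec-sep}

\begin{prop}\label{prop-sep}
Under the hypothesis of Theorem $\ref{thm-main}$, there is an effectively computable $\mathcal C=\mathcal C(f,q,A,B)$ such that equation \eqref{main} has no solution with $m\ge\mathcal C$ and $n\ge\mathcal Cm$.
\end{prop}

\begin{proof}
Suppose that there is such a solution, with $\mathcal C$ large.
The implied constants in this proof are effectively computable and depend only on $f,q,A,B$.
We have $f(z)\ne0$, so Lemma \ref{lem-unbal} gives an unbalanced pair $(g,Q)$.

Let $\rho_i$ run over the distinct roots of $f$, and let $e_i$ be the multiplicity of $\rho_i$.
Let $\theta_1,\dots,\theta_d$ be the roots of $f-Aq^m$.
All of these are algebraic integers; let $\mathbb K$ be the field they generate.
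For a place $v$ of $\mathbb K$, let $|\cdot|_v$ extend a standard absolute value of $\Q$, and put $n_v=[\mathbb K_v:\Q_v]/[\mathbb K:\Q]$.
At the infinite places,
\begin{equation}\label{arch}
|\theta_j|_v\asymp q^{m/d},\qquad|z|_v\asymp q^{n/d}.
\end{equation}

\smallskip\noindent\emph{The places above $q$.}
Let $v\mid q$.
As $m$ is large, each $\theta_j$ is $v$-adically close to exactly one $\rho_i$, say for $i=i(v,j)$, and
\begin{equation}\label{near1}
|\theta_j-\rho_i|_v\asymp|q|_v^{m/e_i}.
\end{equation}
Consequently $|f'(\theta_j)|_v\asymp|\theta_j-\rho_i|_v^{e_i-1}\gg|q|_v^m$.
Choose $j(v)$ so that $\theta_{j(v)}$ is as close as possible to $z$.
From $\prod_j(z-\theta_j)=Bq^n$ and the ultrametric inequality, we get
\begin{equation}\label{near2}
|z-\theta_{j(v)}|_v\le\frac{|Bq^n|_v}{|f'(\theta_{j(v)})|_v}\ll|q|_v^{\,n-m}.
\end{equation}

Give $v$ the mass $\omega_v=n_v\log(1/|q|_v)/\log q$.
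The total mass is $1$, and the places above $Q$ have mass $e/d+\delta$.
Hence there is an index $j_0$ such that the places $v\mid Q$ with $j(v)=j_0$ have mass at least $e/d^2+\delta/d$.
At these places $\rho_{i(v,j_0)}$ is a root of $g$, by \eqref{unbal} and \eqref{near2}.
Put $\theta=\theta_{j_0}$, and let $\pi_{ij}$ be the mass of the places $v\mid q$ with $i(v,j_0)=i$ and $j(v)=j$.
Then
\[
\sum_{i\,:\,g(\rho_i)=0}\Bigl(\pi_{ij_0}-\frac{e_i}{d^2}\Bigr)\ge\frac\delta d.
\]
Since $\sum_{i,j}\pi_{ij}=1$ and $\sum_ie_i=d$, the Cauchy--Schwarz inequality gives
\[
\Pi:=\sum_{i,j}\frac{\pi_{ij}^2}{e_i}
=\frac1{d^2}+\sum_{i,j}\frac1{e_i}\Bigl(\pi_{ij}-\frac{e_i}{d^2}\Bigr)^2
\ge\frac{1+\delta^2/d}{d^2}.
\]
Choose $\varepsilon>0$, depending only on $d$ and $\delta$, with $(1-\varepsilon)\sqrt{1+\delta^2/d}\ge1+\varepsilon$.
The numbers $\tau_{ij}=(1-\varepsilon)\pi_{ij}/(e_i\sqrt\Pi)$ then satisfy
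\begin{equation}\label{tau}
\sum_{i,j}e_i\tau_{ij}^2=(1-\varepsilon)^2,\qquad
\sum_{i,j}\pi_{ij}\tau_{ij}\ge\frac{1+\varepsilon}d.
\end{equation}

\smallskip\noindent\emph{The auxiliary polynomial.}
Let $\lambda$ be an integer which is large in terms of all the preceding data, including the solution. Put
\[
D_1=n\lambda,\qquad D_2=m\lambda,\qquad Z=mn\lambda\log q.
\]
Note that $D_1+mD_2\ll Z/\mathcal C$.
We look for $P\in\mathbb K[S,T]$, involving only the monomials $S^sT^t$ with $s/D_1+t/D_2\le1$, such that for all $i$ and $j$
\[
\partial^{s,t}P(\rho_i,\theta_j)=0\qquad\text{whenever}\quad\frac{s}{e_iD_1}+\frac t{D_2}<\tau_{ij}.
\]
As $\lambda\to\infty$, the number of unknowns is asymptotic to $D_1D_2/2$. By \eqref{tau}, the number of equations is asymptotic to $(1-\varepsilon)^2D_1D_2/2$.
Each equation has height $O(D_1+mD_2)$.
Siegel's lemma over $\mathbb K$ \cite[Section 2.9]{BG} therefore gives a solution $P\ne0$ with $\h(P)\ll Z/\mathcal C$.
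The term involving the discriminant of $\mathbb K$ is absorbed here, because it does not depend on $\lambda$.

By \eqref{arch}, both $D_1\h(\theta)$ and $D_2\h(z)$ equal $Z/d+O(Z/\mathcal C)$.
So Proposition \ref{roth} applies at $(\theta,z)$ with some $\sigma\ll1/\mathcal C$.
It yields $s_0,t_0$ with
\[
\xi:=\partial^{s_0,t_0}P(\theta,z)\ne0,\qquad\iota:=\frac{s_0}{D_1}+\frac{t_0}{D_2}\ll\mathcal C^{-1/2}.
\]

\smallskip\noindent\emph{The product formula.}
Let $|P|_v$ be the largest $v$-adic absolute value of a coefficient of $P$.
At an infinite place, \eqref{arch} and the choice of monomials give
\[
\log|\xi|_v\le\log|P|_v+Z/d+O(D_1).
\]
At every finite place, $|\xi|_v\le|P|_v$.
If $v\mid q$, put $i=i(v,j_0)$ and $j=j(v)$, and expand $\partial^{s_0,t_0}P$ about $(\rho_i,\theta_j)$.
The term $(S-\rho_i)^s(T-\theta_j)^t$ can occur only if
\[
\frac{sm}{e_i}+tn=mn\lambda\Bigl(\frac s{e_iD_1}+\frac t{D_2}\Bigr)\ge mn\lambda\,(\tau_{ij}-\iota).
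\]
So \eqref{near1} and \eqref{near2} give
\[
n_v\log|\xi|_v\le n_v\log|P|_v-\omega_v(\tau_{ij}-\iota)Z+O(D_1+mD_2).
\]
Summing over all places, dividing by $Z$ and using \eqref{tau}, we find that
\[
0\le\frac1d-\sum_{i,j}\pi_{ij}\tau_{ij}+O(\mathcal C^{-1/2})\le-\frac\varepsilon d+O(\mathcal C^{-1/2}).
\]
This is false when $\mathcal C$ is large enough.
\end{proof}

\section{Proof of Theorem \ref{thm-main} and its corollaries}\label{sec-proof}

\begin{proof}[Proof of Theorem $\ref{thm-main}$]
We may assume that $f(z)\ne0$.
Take $\mathcal C$ large enough for Lemma \ref{lem-unbal} and Proposition \ref{prop-sep}.
If $m\ge\mathcal C$, then $n<\mathcal Cm$, and Proposition \ref{prop-comp} applies with $\Gamma$ depending effectively on $f,q,A,B$ alone.
So either $m$ is effectively bounded, or \eqref{struct} holds with $m_0$ and $n_0$ effectively bounded.

In the first case, $f-Aq^m$ lies in a computable finite set and takes the value $Bq^n$ at $z$.
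If it has two distinct roots, Proposition \ref{gpf} bounds $z$.
Otherwise it equals $(T-r)^d$ with $r\in\Q$, and the solution is parametric with $l=0$.

In the second case, $l<k\le d$, and the identity in \eqref{struct} confines $\phi$ to a computable finite set.
If $\phi$ has two distinct roots, we clear denominators in $\phi(z)=q^t$ and apply Proposition \ref{gpf}.
Otherwise $\phi$ is a constant times $(T-r)^{d/k}$ with $r\in\Q$, and \eqref{struct} shows that the solution is parametric.
\end{proof}

Corollary \ref{cor-BL} follows from Theorem \ref{thm-main} and the next lemma.

\begin{lem}\label{lem-param}
Let $k>l\ge1$.
A parametric solution of $z^k-z^l=-q^m+q^n$ with $z\ge1$ satisfies $z^k=q^n$.
\end{lem}

\begin{proof}
We have $T^k-T^l=A'(T-r)^{l'}+(T-r)^k$ with $l'<k$, and $q^n=(z-r)^k$.
So $r$ is an integer. Suppose that $r\ne0$.
If $l'<k-1$, the coefficient of $T^{k-1}$ gives $kr\in\{0,1\}$, which is impossible.
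If $l'=k-1$, then $r$ is a nonzero root of $T^k-T^l$ of multiplicity $k-1$.
This forces $k=2$, $r=1$ and $A'=1$, whence $-q^m=z-1$, which is also impossible.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor-digits}$]
Let $z^d=1+Aq^m+Bq^n$ with $z,d\ge2$.
We first bound $d$ by the usual argument; the implied constants depend on $q,A,B$.
For a prime $p\mid q$,
\[
m\le\nu_p(z^d-1)\le\nu_p(z^{2(p-1)}-1)+\nu_p(d)\ll\log z+\log d.
\]
Write $n=ds+s'$ with $0\le s'<d$. Then $q^s\le z$, and
\[
0<d\log(z/q^s)-s'\log q-\log B\ll q^{m-n}.
\]
Proposition \ref{matveev} gives $n-m\ll\log z\,\log d$.
Thus $d\log z\ll n\ll\log z\,\log d$, and $d$ is effectively bounded.

For each remaining $d$, apply Theorem \ref{thm-main} to $f=T^d-1$.
A parametric solution comes from an identity $T^d-1=A'(T-r)^l+(T-r)^d$.
If $l=0$, then $r=0$ and $Aq^m=-1$, which is excluded.
If $l\ge1$, then $r=\pm1$ and $l=1$, and the coefficient of $T^{d-1}$ forces $d=2$ and $A'=2r$.
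In that case $A^2q^{2m}=4(z-r)^2=4Bq^n$.
\end{proof}

\section{Proofs of Theorems \ref{thm-fixed} and \ref{thm-almost}}\label{sec-pillai}

The implied constants in this section are absolute. Up to the end of the proof of Theorem \ref{thm-fixed}, they are also effectively computable.
Suppose that
\begin{equation}\label{two}
a^x-b^y=a^X-b^Y=c>0,\qquad x<X,\quad y<Y.
\end{equation}
For both theorems we may replace $b$ by $b^{\gcd(y,Y)}$, so we assume that $\gcd(y,Y)=1$.
Put
\[
\alpha=\log a,\qquad\beta=\log b,\qquad j=X-x,\qquad L=2+\alpha\log X.
\]
As $c<a^x\le a^X/2$ and $b^y<a^x$, we have
\begin{equation}\label{sizes}
0<X\alpha-Y\beta\le2a^{-j},\qquad X/x\ll Y,\qquad\log Y\ll L.
\end{equation}

Write $a=a_1a_2$ and $b=b_1b_2$, where $a_1$ and $b_1$ are the largest divisors of $a$ and $b$ composed of primes dividing $\gcd(a,b)$.
From $a^x(a^j-1)=b^y(b^{Y-y}-1)$ we get
\begin{equation}\label{split}
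a_1^x=b_1^y,\qquad a_2^x\,(a^j-1)=b_2^y\,(b^{Y-y}-1).
\end{equation}
Here $\gcd(a_2,b_2)=1$, and $a_2>1$ because $a^x>b^y$.

In the last case of the next lemma we apply Proposition \ref{bugeaud} with a modulus whose logarithm is comparable to the heights. This idea is due to Miyazaki and Pink \cite{MP2,MP3}.

\begin{lem}\label{lem-Y}
$Y\ll L^8$.
\end{lem}

\begin{proof}
By \eqref{split},
\[
y(X\alpha-Y\beta)=yX\log a-xY\log a_1-yY\log b_2.
\]
So Proposition \ref{matveev} and \eqref{sizes} give
\begin{equation}\label{j}
j\alpha\ll L^3\max\{1,\log b_2\}.
\end{equation}

Suppose first that $b_2=1$. Then $j\alpha\ll L^3$. By \eqref{split}, the linear form
\[
(Y-y)x\log a_1-xy\log a_2-y\log(a^j-1)
\]
equals $-y\log(1-b^{\,y-Y})$.
Proposition \ref{matveev} gives $(Y-y)\beta\ll L^6$.
Since $2^x\le a_2^x<b^{Y-y}$, we obtain $X\ll L^6$ and $Y\ll X\alpha\ll L^7$.

Now let $b_2>1$. As $b_2^y$ divides $a^j-1$, inequality \eqref{j} gives
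\begin{equation}\label{yj}
y\ll L^3,\qquad j\alpha\ll L^3\beta.
\end{equation}
If $a_1>1$, then $x\log2\le y\beta$ by \eqref{split}. So $Y\beta<(x+j)\alpha\ll L^4\beta$.

It remains to treat $a_1=1$, that is, $\gcd(a,b)=1$.
The integer $w=(a^j-1)/b^y$ satisfies
\[
a^xw=b^{Y-y}-1.
\]
If $x\le j$, then $Y\beta<2j\alpha$, and \eqref{yj} suffices.
If $x>j$ and $w=1$, then $Y-y\le2$ by Mih\u ailescu's theorem \cite{Mi}, and again \eqref{yj} suffices.
Otherwise write $x=uj+x_0$ with $u\ge1$ and $0\le x_0<j$, and put
\[
\gamma_1=a^{2j},\qquad\gamma_2=(a^{x_0}w)^{-2}.
\]
These numbers are multiplicatively independent, since $w>1$ is prime to $a$.
We have $a^j\equiv1$ and $a^{x_0}w\equiv-1\pmod b$. So both are congruent to $1$ modulo $b$, and also modulo $4$ if $b$ is even.
Moreover $\nu_b(\gamma_1^u-\gamma_2)\ge Y-y$.
Proposition \ref{bugeaud} with $M=b$ and $H=4j\alpha$ gives
\[
Y-y\ll\frac{(j\alpha)^2}{\beta^4}\,(\log X+\beta)^2\ll L^8.
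\]
Together with \eqref{yj}, this proves the lemma.
\end{proof}

Put
\[
\delta=\Bigl|\frac{\log a_1}{\log a}-\frac yY\Bigr|.
\]
We have $a_1^Y\ne a^y$, because $a_2>1$ is prime to $a_1$. So $0<\delta<1$.

\begin{lem}\label{lem-X}
$X\le(L/\delta)^{O(1)}$.
\end{lem}

\begin{proof}
The triple $(b,x,X)$ solves equation \eqref{main} with $f=T^Y-T^y$, $q=a$, $A=-1$ and $B=1$.
By \eqref{split}, $a_1^x$ divides $b^y$, and $a_2^x$ divides $b^{Y-y}-1$.
Hence one of $(T^y,a_1)$ and $(T^{Y-y}-1,a_2)$ is an unbalanced pair, with the value of $\delta$ just defined.
By \eqref{sizes} and Lemma \ref{lem-Y}, Proposition \ref{prop-comp} applies with $\Gamma\ll L^8/\delta$.

Suppose that \eqref{struct} holds.
Then $\phi$ is linear, by Lemma \ref{lem-red}\,(i) applied to $f$. So the solution is parametric, and Lemma \ref{lem-param} gives $b^Y=a^X$, contrary to $c>0$.
Therefore $x\le\Gamma^{O(1)}$, and the lemma follows from $X\ll xY$.
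\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm-fixed}$]
Apply Proposition \ref{matveev} to $Y\log a_1-y\log a$, whose absolute value is $\delta Y\alpha$.
With Lemma \ref{lem-Y}, this gives $\log(1/\delta)\ll\alpha^2\log L$.
By Lemma \ref{lem-X},
\[
\log X\ll\alpha^2\log(2+\alpha\log X),
\]
and hence
\begin{equation}\label{Xbound}
\log X\ll\alpha^2\log(2+\alpha).
\end{equation}
Since $b$ and $c$ are less than $a^X$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm-almost}$]
Let $N$ be large, and suppose that \eqref{two} holds with $a\le N$.
By \eqref{Xbound} and Lemma \ref{lem-Y}, both $L$ and $Y$ are at most $(\log N)^{O(1)}$.
We distinguish two cases.

\smallskip\noindent\emph{Case $X>N^{1/30}$.}
By Lemma \ref{lem-X}, there is an absolute constant $\kappa>0$ such that
\[
|(Y-y)\log a_1-y\log a_2|=\delta Y\alpha\le N^{-\kappa}.
\]
Fix $y$, $Y$ and the smaller of $a_1,a_2$, say $a'$; thus $a'\le\sqrt N$.
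The other factor is at most $N/a'$, and its logarithm lies in one of two intervals of length at most $2N^{-\kappa}$.
So it takes $O(1+N^{1-\kappa}/a')$ values.
Summing over $a'$, $y$ and $Y$, we get at most $(N^{1/2}+N^{1-\kappa})(\log N)^{O(1)}$ values of $a$.

\smallskip\noindent\emph{Case $X\le N^{1/30}$.}
There are at most $N^{1/15}(\log N)^{O(1)}$ choices of $(x,y,X,Y)$. Fix one of them.
The point $(a,b)$ is a zero of a $\Q$-irreducible factor $F(U,T)$ of $T^Y-T^y-U^X+U^x$.
There are at most $Y$ such factors.

We claim that $\deg_TF\ge2$.
Otherwise $b=\phi(a)$, where $\phi\in\Z[U]$ has degree $k=X/Y$ and
\[
\phi^Y-\phi^y=U^X-U^x.
\]
The $Y-y+1$ distinct roots of $T^Y-T^y$ have at least $(Y-y)k+1$ distinct preimages under $\phi$.
So $X-x\ge(Y-y)k$, that is, $x\le yk$.
Hence $\phi^Y-U^X=\phi^y-U^x$ has degree at most $X-k$, which forces $\phi=\pm U^k+r$ with $r\in\Z$.
Compare the coefficients of $U^{X-k}$.
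With the plus sign we get $Y|r|\le1$, so $r=0$ and $c=0$.
With the minus sign we get $Y|r|\le2$, so $b<0$.
Both are impossible, and the claim follows.

Embed the curve $F=0$ in $\mathbb A^3$ by $(U,T)\mapsto(U,T,U^X)$.
The function $U^X$ has degree $X\deg_TF$ on the curve. From this and B\'ezout's theorem, the degree $D$ of the image satisfies
\[
2X\le D\le X\max\{X,Y\}\le N^{1/15}.
\]
The coordinates of the image of $(a,b)$ are at most $N^X$.
By Proposition \ref{ccdn}, there are $O(N^{1/2+4/15})$ such points.
So this case contributes at most $N^{5/6}(\log N)^{O(1)}$ values of $a$.

\smallskip
The theorem follows, with any $\eta<\min\{\kappa,1/6\}$.
\end{proof}

\section{Open problems}

When $f$ is irreducible there is no unbalanced pair, and our method gives nothing.
For example, it does not apply to $z^2-17=2^m+2^n$.

\begin{prob}
Prove Theorem $\ref{thm-main}$ for every $f$ with at least two distinct roots.
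\end{prob}

The bound in Theorem \ref{thm-fixed} is as large as it is because $\delta$ can be very small.
This happens when $a=k(k+1)$, $a_1=k$ and $y/Y=1/2$.

\begin{prob}
Show that \eqref{two} implies $X\ll(\log a)^{O(1)}$, whatever the value of $\gcd(a,b)$.
\end{prob}

\end{document}
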